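\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Zp}{\mathbb{Z}_p}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ab}{Ab}

\begin{document}

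\title{The Abelian Envelopes of the Partition Category in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the tensor functors from the partition category to abelian tensor categories over a field of characteristic $p>0$. Each one factors, in an essentially unique way, either through the representations of a finite symmetric group or through one of a family of categories $\cS_t$ indexed by the $p$-adic integers. This is the modular counterpart of the conjecture of Deligne which Comes and Ostrik proved in characteristic zero. We also show that $\cS_t$ has the same center as the partition category. The proof rests on a uniform vanishing theorem for the first cohomology of submodules of tensor space.
\end{abstract}

\section{Introduction}

\subsection*{Background}

Let $\kk$ be a field and let $V_n=\kk^n$ be the permutation module of the symmetric group $S_n$. The partition algebras $\mathcal{A}_{2k}(\delta)$ of Martin and Jones interpolate the algebras $\End_{S_n}(V_n^{\otimes k})$, with $\delta$ in place of $n$. They are endomorphism algebras in the partition category $\cP(\delta)$, and the main difficulties of the subject lie at the parameters where they are not semisimple.

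One way into the non-semisimple case is through the center. Over $\mathbb{C}$, Creedon \cite{Cre} proved that the supersymmetric polynomials in the normalised Jucys--Murphy elements are central, that they give the whole center of $\mathcal{A}_{2k}(\delta)$ when this algebra is semisimple, and that they always separate its blocks. Brundan and Vargas \cite{BV} developed this approach for the category $\cP(\delta)$. The blocks in positive characteristic, for $\delta\neq0$, were found by Bowman, De Visscher and King \cite{BDK}.

Blocks are the coarsest part of the non-semisimple structure. The finest part consists of the kernels and images of all elements of the partition algebras acting on tensor space, together with the inclusions among them. This structure is present well beyond $V_n$. If $A$ is an \'etale algebra of dimension $\delta$ in an abelian symmetric tensor category, then $\mathcal{A}_{2k}(\delta)$ acts on $A^{\otimes k}$, and one can ask which data attached to $A$ determine these inclusions. Equivalently, one asks for the universal abelian tensor categories receiving a functor from $\cP(\delta)$.

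In characteristic zero, Deligne \cite[\S8]{Del} constructed a candidate and conjectured its universal property, and Comes and Ostrik \cite{CO} proved the conjecture. Thus an \'etale algebra either comes from some $\Rep(S_n)$, or comes from a single category which depends only on $\delta$.

\subsection*{The Modular Case}

In characteristic $p$ the parameter $\delta$ is not enough. Deligne, in a letter to Ostrik, considered ultraproducts of the categories $\Rep(S_n)$ in which $n$ tends to a $p$-adic integer $t$. He conjectured that the subcategory generated by $(V_n)$ depends only on $t$, and this was shown by Harman \cite{Har}. The number $t$ is also visible in the $p$-adic dimensions of Etingof, Harman and Ostrik \cite{EHO}, and in the measures of Harman and Snowden \cite{HS}. On the abstract side, Coulembier \cite{Cou} proved that the faithful tensor functors out of a rigid category are governed by a family of universal categories, its \emph{local abelian envelopes}.

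Harman's theorem compares symmetric groups with one another. An \'etale algebra in an arbitrary tensor category need not be a limit of finite sets, so it might carry invariants beyond $t$ and give rise to further envelopes. As far as we know, it has been open whether this happens. We prove that it does not.

\begin{main}
Let $\kk$ be any field of characteristic $p>0$. For each $t\in\Zp$ there is a pretannakian category $\cS_t$ over $\kk$, containing $\cP(t \bmod p)$ as a full tensor subcategory, such that the following holds. Every \'etale algebra in a tensor category $\cC$ over $\kk$ is the image of the standard \'etale algebra under an exact tensor functor
\[ \Rep(S_n)\to\cC\quad(n\geq0),\qquad\text{or}\qquad \cS_t\to\cC\quad(t\in\Zp). \]
The source of this functor is uniquely determined, and the functor is unique up to unique isomorphism compatible with the algebra.
\end{main}

This is \emph{Theorem \ref{Main}}. No finiteness condition is imposed on $\cC$. For finite $\kk$, the category $\cS_t$ is the ultraproduct category of Deligne and Harman (\emph{Proposition \ref{Envelope}}). We deduce that the $\cS_t$ with $t\equiv\delta$ are exactly the local abelian envelopes of $\cP(\delta)$, and that each has the same center as $\cP(\delta)$ (\emph{Corollaries \ref{Local} and \ref{Center}}). So the center, and hence the block decomposition, sees only the first digit of $t$, while kernels and images see every digit and nothing more.

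In characteristic zero a morphism of $\cP(\delta)$ splits once finitely many points have been marked. In characteristic $p$ this fails because of the cohomology of symmetric groups (\emph{Example \ref{Tournament}}). Our remedy is to choose a linear order as well, and to control how the splitting depends on it. The proof has two steps.
\begin{itemize}
\item[(1)] A solvable $S_n$-invariant linear system on tensor space has a solution which depends equivariantly on a few marked points and on a linear order. The dependence on the order has degree bounded independently of $n$ (\emph{Theorem \ref{Section}}).
\item[(2)] Functions of bounded degree of a linear order make sense for every \'etale algebra, and the identities between them depend only on $t$. Hence the solution from (1) is a solution everywhere (\emph{Theorem \ref{Comparison}}).
\end{itemize}

Several ingredients have antecedents. \emph{Proposition \ref{Shift}} is an analogue, for arbitrary submodules at a fixed $n$, of Nagpal's shift theorem for FI-modules \cite{Nag}. \emph{Proposition \ref{Dold}} adapts Dold's transfer argument \cite{Dold}, which Nagpal and Snowden \cite{NS} used to study periodicity. The filtration of functions on linear orders appears in the work of Reiner, Saliola and Welker \cite{RSW}, and ordered \'etale algebras are studied in \cite{CHS}.

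The paper is organised as follows. Section 2 introduces the partition category and the functions on linear orders. Section 3 concerns symmetric groups only and carries out step (1). Section 4 defines the $p$-adic dimension of an \'etale algebra and carries out step (2). In Section 5 we construct $\cS_t$, prove its universal property, and identify its center.

\section{Definitions}

From now on $\kk$ is a field of characteristic $p>0$, representations are finite dimensional over $\kk$, and $[k]=\{1,\dots,k\}$. In this section we fix our conventions for the partition category and introduce the modules that will be used to split its morphisms.

\subsection{The Partition Category $\cP(\delta)$} \

A \emph{tensor category} is an essentially small $\kk$-linear abelian rigid symmetric monoidal category with $\End(\one)=\kk$. It is \emph{pretannakian} if all its objects have finite length. A \emph{tensor functor} is a $\kk$-linear symmetric monoidal functor. In a tensor category the product $\otimes$ is exact and $\one$ is simple, and exact tensor functors between tensor categories are faithful \cite[\S1]{DM}. An \emph{\'etale algebra} is a commutative algebra whose trace form is non-degenerate.

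For $\delta\in\kk$, consider the monoidal category with objects $X^{\otimes k}$ whose morphisms are linear combinations of partition diagrams. Composition is by concatenation, with a factor $\delta$ for each closed component, so that $\End(X^{\otimes k})=\mathcal{A}_{2k}(\delta)$. By \cite[Proposition 8.3]{Del}, evaluation at $X$ identifies tensor functors from this category to a tensor category $\cC$ with \'etale algebras of dimension $\delta$ in $\cC$. For $V_n$ we regard the basis vectors as orthogonal idempotents.

In the Karoubi envelope, let $X^{[k]}$ be the summand of $X^{\otimes k}$ cut out by the condition that all $k$ entries be distinct. Its realisation $V_n^{[k]}$ has the injections $[k]\to[n]$ as a basis.

\begin{defn}
Let $\cP(\delta)$ be the category of finite direct sums of the objects $X^{[j]}$. Such a sum has \emph{degree at most $k$} if only indices $j\leq k$ occur. Given an \'etale algebra $A$ of dimension $\delta$, we write $P_A$ and $f_A$ for the images of an object $P$ and a morphism $f$ of $\cP(\delta)$. When $A=V_n$ we write $P_n$ and $f_n$.
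\end{defn}

An injection $\iota:[b]\to[c]$ gives a morphism $\pi_\iota:X^{[c]}\to X^{[b]}$, which sends a tuple $x$ to $x\circ\iota$. Its transpose $\pi_\iota^\vee$ sends a tuple to the sum of its extensions. We drop $\iota$ when it is the standard inclusion. The following facts are the usual properties of the orbit basis of the partition algebra.

\begin{lem}\label{Orbit} \
\begin{itemize}
\item[(1)] $X^{[k]}$ is a self-dual commutative algebra on which $S_k$ acts, and $X^{\otimes k}$ belongs to $\cP(\delta)$. The object $X^{[a]}\otimes X^{[b]}$ is the direct sum, over the partial matchings between $[a]$ and $[b]$, of the objects $X^{[a+b-i]}$, where $i$ is the size of the matching.
\item[(2)] $\Hom(X^{[a]},X^{[c]})$ has a basis indexed by partial matchings. Each basis element is a composite $\pi_\iota\circ\pi^\vee:X^{[a]}\to X^{[a+j]}\to X^{[c]}$ with $j\leq c$.
\item[(3)] If $n=\delta$ in $\kk$, then the functor $\cP(\delta)\to\Rep(S_n)$ is full. It is injective on $\Hom(X^{[a]},X^{[c]})$ when $n\geq a+c$.
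\end{itemize}
\end{lem}

We say that $A$ has \emph{size $n$} if $A^{[n]}\neq0$ and $A^{[n+1]}=0$. We say that $A$ is \emph{infinite} if $A^{[k]}\neq0$ for all $k$. Since $A^{[k+1]}$ is a summand of $A^{[k]}\otimes A$, exactly one of these possibilities occurs.

\begin{ex}\label{Tournament}
Let $p=2$, let $\sigma$ be the flip of $X^{[2]}$, and put
\[ \alpha=(1+\sigma,\pi):X^{[2]}\to X^{[2]}\oplus\one,\qquad v=(\pi^\vee,0):\one\to X^{[2]}\oplus\one. \]
A solution of $\alpha_n(h)=v_n$ is a function on pairs with $h(x,y)+h(y,x)=1$ and $\sum h(x,y)=0$. The first equation forces the sum to equal $\binom n2$. Hence solvability depends on $n$ modulo $4$, and not only on $\delta$. No solution is fixed by a transposition, so marking a bounded number of points does not produce an invariant one. However, when $\binom n2$ is even, every linear order gives a solution, namely the indicator function of $x<y$.
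\end{ex}

\subsection{Functions on Linear Orders} \

An \emph{FI-module} is a functor from finite sets and injections to vector spaces. We write $M(n)$ for its value on $[n]$, and $S_U$ for the symmetric group of a finite set $U$. An $S_j$-module $W$ gives an FI-module
\[ I(W)(U)=\bigoplus_{K\subseteq U,\ |K|=j}W(K), \]
where $W(K)$ is $W$ transported to $K$. Thus $I(W)(n)$ is induced from $S_j\times S_{n-j}$, with the second factor acting trivially. The functor $I$ is exact, and $I(\kk S_j)$ is the free FI-module on a generator in degree $j$.

\begin{defn}
Let $F(U)$ be the algebra of $\kk$-valued functions on the set of linear orders of $U$. For $K\subseteq U$ we identify $F(K)$ with the functions that depend only on the order induced on $K$. For $a,N\geq0$ we define FI-modules
\[ F^a(U)=F([a]\sqcup U),\qquad F^a_N(U)=\sum_{K\subseteq U,\ |K|\leq N}F^a(K). \]
We put $F^a_{-1}=0$ and $F_N=F^0_N$.
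\end{defn}

The group $S_j$ permutes linear orders freely, so $F^a(j)$ is a free $\kk S_j$-module. For $m\in F^a(j)^{S_j}$ and $n\geq j$ we write
\[ m^{(n)}=\sum_{K\subseteq[n],\ |K|=j}m_K\ \in F^a_j(n)^{S_n}, \]
where $m_K$ is $m$ transported to $K$.

Let $K\subseteq U$ and fix an order on $U\setminus K$. Define $\rho_K:F^a(U)\to F^a(K)$ by evaluating on the orders in which $U\setminus K$ comes last, in the fixed order. This map is $S_K$-equivariant, is the identity on $F^a(K)$, and sends $F^a(K')$ into $F^a(K\cap K')$. In particular it preserves the filtration by $N$.

\begin{lem}\label{Graded}
We have $F^a_N/F^a_{N-1}\cong I(W)$, where $W=F^a(N)/F^a_{N-1}(N)$.
\end{lem}

\begin{proof}
There is an evident surjection $I(W)(U)\to F^a_N(U)/F^a_{N-1}(U)$. For $|K|=N$, the map $\rho_K$ induces a map from the target to $W(K)$. This is the identity on $W(K)$ and is zero on the other summands. Hence the surjection is injective.
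\end{proof}

\section{Symmetric Groups}

This section contains step (1). We first show that the low cohomology of $F^a_N(n)$ comes from subsets of bounded size. We then show that every submodule of tensor space is built from induced modules once a few points have been marked.

\subsection{Cohomology of the Modules $F^a_N$} \

Let $M=F^a_N$ and $j\leq n$. We have maps
\[ \tr_j^n:H^i(S_j,M(j))\to H^i(S_n,M(n)),\qquad d_j^n:H^i(S_n,M(n))\to H^i(S_j,M(j)). \]
The first is inflation to $S_j\times S_{n-j}$, followed by the inclusion $M(j)\subseteq M(n)$ and by corestriction. The second is restriction to $S_j$ followed by $\rho_{[j]}$, where $j+1,\dots,n$ are placed last in increasing order. Note that $d_e^jd_j^n=d_e^n$.

\begin{prop}\label{Dold}
For $i\in\{0,1\}$, the space $H^i(S_n,F^a_N(n))$ is spanned by the images of the maps $\tr_j^n$ with $j\leq N+2i$.
\end{prop}

\begin{proof}
We first show that $d_{j-1}^j$ is injective when $j>N+2i$. Consider a factor $F^a_m/F^a_{m-1}=I(W)$ with $m\leq N$. On it, $\rho_{[j-1]}$ is the projection onto the summands $W(K)$ with $j\notin K$. By Shapiro's lemma the induced map on cohomology is the restriction
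\[ H^i(S_m\times S_{j-m},W)\to H^i(S_m\times S_{j-m-1},W). \]
For $i=0$ and $j>m$ this is the identity of $W^{S_m}$. For $i=1$ we have
\[ H^1(S_m\times S_r,W)=H^1(S_m,W)\oplus\Hom(S_r,W^{S_m}). \]
A homomorphism from $S_r$ to an abelian group is determined by its value on $(1\,2)$, so the restriction is injective when $j-m-1\geq2$. The long exact sequences of the filtration and the four lemma now give the claim.

Next let $b\in H^i(S_j,M(j))$ satisfy $d_e^jb=0$ for all $e<j$. Mackey's formula writes $d_j^n\tr_j^nb$ as a sum over the $S_j$-orbits of $j$-element subsets $K\subseteq[n]$. Choose the representative $K$ with $K\cap[j]=[e]$. On $M(K)$ the map $\rho_{[j]}$ places $K\setminus[e]$ last in increasing order. So the term belonging to $K$ is $\tr_e^jd_e^jb$. Only $K=[j]$ contributes, and therefore $d_j^n\tr_j^nb=b$.

Finally let $c\in H^i(S_n,M(n))$ be non-zero, and let $j$ be minimal such that $b=d_j^nc\neq0$. The first paragraph gives $j\leq N+2i$. The second gives $d_j^n(c-\tr_j^nb)=0$. So $c-\tr_j^nb$ is either zero or has a larger value of $j$, and we conclude by descending induction on $j$.
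\end{proof}

\begin{cor}\label{Low} \
\begin{itemize}
\item[(1)] Every element of $F^a_N(n)^{S_n}$ has the form $\sum_{j\leq N}m_j^{(n)}$ with $m_j\in F^a(j)^{S_j}$.
\item[(2)] The map $H^1(S_n,F^a_N(n))\to H^1(S_n,F^a_{N+2}(n))$ is zero.
\item[(3)] For every $S_a$-module $W$, the following map is zero:
\[ H^1(S_n,I(W)(n)\otimes F_N(n))\to H^1(S_n,I(W)(n)\otimes F_{N+a+2}(n)). \]
\end{itemize}
\end{cor}

\begin{proof}
(1): This is the case $i=0$ of the proposition.

(2): For $j\leq N+2$ the module $F^a_{N+2}(j)=F^a(j)$ is free over $\kk S_j$, so its first cohomology vanishes. Now apply the case $i=1$.

(3): We may assume $n\geq a$. By Shapiro's lemma we may work with the group $S_a\times S_{n-a}$ and the coefficients $W\otimes F_N(n)$. We have inclusions
\[ F_N(n)\subseteq F^a_N(n-a)\subseteq F^a_{N+2}(n-a)\subseteq F_{N+a+2}(n). \]
The two middle modules decompose according to the order induced on $[a]$, and $S_a$ permutes the summands freely. After tensoring with $W$ they are therefore induced from $S_{n-a}$. By Shapiro's lemma again, the middle inclusion induces a sum of copies of a direct summand of the map in (2).
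\end{proof}

\subsection{Submodules of Tensor Space} \

Call an $S_U$-module \emph{induced of degree at most $k$} if it has the form $\bigoplus_{j\leq k}I(W_j)(U)$. If $P\in\cP(\delta)$ has degree at most $k$, then $P_n$ is of this form. Let $W$ be an $S_k$-module and $Y\subseteq U$. On restriction to $S_{U\setminus Y}$, the module $I(W)(U)$ is the direct sum of $I(W)(U\setminus Y)$ and an induced module of degree at most $k-1$. The latter comes from the subsets that meet $Y$.

\begin{prop}\label{Shift}
Let $M$ be a submodule of an induced $S_U$-module of degree at most $k$, and let $Y\subseteq U$ have $k(k+1)$ elements. Then the restriction of $M$ to $S_{U\setminus Y}$ has a filtration with at most $2^{k+1}-1$ factors, each induced of degree at most $k$.
\end{prop}

\begin{proof}
We use induction on $k$. For $k=0$ the action is trivial and there is nothing to prove. Let $k\geq1$, and let $I(V)(U)$ be the part of degree $k$ of the ambient module. Its elements are the $S_k$-equivariant functions from injective $k$-tuples in $U$ to $V$. For $m\in M$, let $m(x)$ be the value of its degree $k$ component at $x$. For disjoint injective $k$-tuples $x$ and $z$ put
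\[ D_{x,z}(m)=\sum_{J\subseteq[k]}(-1)^{|J|}m(x^J), \]
where $x^J$ is obtained from $x$ by replacing $x_i$ with $z_i$ for all $i\in J$. As $S_U$ is transitive on such pairs, $W=D_{x,z}(M)$ does not depend on $(x,z)$. Permuting the entries of $x$ and $z$ simultaneously shows that $W$ is an $S_k$-submodule of $V$.

Choose disjoint injective $k$-tuples $y$ and $y'$ in $Y$. Let $U'$ be the complement of $y$ in $U$, and let $U''$ be the complement of $y'$ in $U'$. Let $r:M\to I(V)(U')$ be the restriction of the degree $k$ component to tuples in $U'$. Then $\ker r$ lies in an induced $S_{U'}$-module of degree at most $k-1$.

For a tuple $x$ in $U'$ and $m\in M$, consider
\[ m'=\prod_{i=1}^k\big(1-(x_i\,y_i)\big)m\ \in M. \]
Its degree $k$ component vanishes on every tuple that avoids both $x_i$ and $y_i$ for some $i$. So $r(m')$ is supported on the rearrangements of $x$, and $m'(x)=D_{x,y}(m)$. It follows that $r(M)\supseteq I(W)(U')$.

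The quotient $r(M)/I(W)(U')$ lies in $I(V/W)(U')$. Its elements are killed by $D_{x,y'}$ for every tuple $x$ in $U''$. They are therefore determined by their values on the tuples that meet $y'$. So this quotient embeds in an induced $S_{U''}$-module of degree at most $k-1$.

We have filtered $M$ with factors $\ker r$, $I(W)(U')$ and $r(M)/I(W)(U')$. Apply the inductive hypothesis to the first and third, using the remaining $k(k-1)$ points of $Y$.
\end{proof}

We view elements of $V\otimes F(n)$ as $V$-valued functions on the linear orders of $[n]$.

\begin{thm}\label{Section}
Put $s=k(k+1)$ and $N=(k+2)2^{k+1}$, and let $n\geq s$. Let $V$ be an induced $S_n$-module of degree at most $k$, and let $E\subseteq V$ be a non-empty $S_n$-stable affine subspace. Then there is an $S_{n-s}$-invariant element of $V\otimes F_N(n)$ all of whose values lie in $E$.
\end{thm}

\begin{proof}
Write $E=e+M$ with $M$ a submodule, and let $G=S_{n-s}$. By \emph{Proposition \ref{Shift}} there is a filtration $M=M_0\supseteq\dots\supseteq M_\ell=0$ of $G$-modules, with $\ell<2^{k+1}$ and with factors induced of degree at most $k$.

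By \emph{Corollary \ref{Low}} (3), the image of any class under
\[ H^1(G,M_i\otimes F_L(n-s))\to H^1(G,M_i\otimes F_{L+k+2}(n-s)) \]
vanishes modulo $M_{i+1}$. It therefore comes from $H^1(G,M_{i+1}\otimes F_{L+k+2}(n-s))$. Starting at $L=0$ and repeating $\ell$ times, we find that $H^1(G,M)\to H^1(G,M\otimes F_N(n))$ is zero.

In particular the cocycle $g\mapsto(ge-e)\otimes1$ is the coboundary of some $\varphi\in M\otimes F_N(n)$. The element $e\otimes1-\varphi$ has the required properties.
\end{proof}

\section{\'Etale Algebras}

Throughout this section $A$ is an \'etale algebra in a tensor category $\cC$. We construct objects of $\cC$ that play the role of $F_N(n)$, and use them to attach a $p$-adic integer $t$ to $A$. We then show that $A$ solves the same linear systems as $V_n$, provided $n$ is large and $p$-adically close to $t$.

\subsection{Linear Orders on an \'Etale Algebra} \

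The next lemma expresses the fact that $S_k$ acts freely on injective tuples.

\begin{lem}\label{Tate}
Let $H\leq S_k$ and let $W$ be an $H$-module. Then all Tate cohomology objects of $H$ with coefficients in $A^{[k]}\otimes W$ vanish. In particular $H_i(H,A^{[k]}\otimes W)=0$ for $i>0$, and the norm map $\Nm:(A^{[k]})_H\to(A^{[k]})^H$ is an isomorphism.
\end{lem}

\begin{proof}
Put $P=A^{[k]}$ and $B=P^H$. For $\sigma\in H$, let $\varepsilon_\sigma:\one\to P\otimes P$ be the idempotent expressing that the second tuple is the first one permuted by $\sigma$. These idempotents are orthogonal. Their sum $\varepsilon$ is invariant under $H\times H$, so by exactness of $\otimes$ it factors through $B\otimes B$. Multiplication sends $\varepsilon$ to $1$.

Consider the functor $Y\mapsto\varepsilon(P\otimes Y)$ on $B$-modules. It is exact, being a summand of an exact functor. It kills no non-zero module, because multiplication by $\varepsilon$ gives a section $Y\to B\otimes Y$ of the action map, and $B\otimes Y\subseteq P\otimes Y$.

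The Tate complex of $P\otimes W$ is a complex of $B$-modules. Our functor sends it to the Tate complex of $\bigoplus_{\sigma\in H}\varepsilon_\sigma(P\otimes P\otimes W)$. Here $H$ permutes the summands freely, so this complex is acyclic. Hence so is the original one.
\end{proof}

Finitely generated FI-modules form an abelian category \cite{CEFN}, in which the free modules provide enough projectives. Let $\Phi$ be the right exact functor from this category to $\cC$ which sends $I(\kk S_k)$ to $A^{[k]}$, and which sends the morphism of free modules given by an injection $\iota$ to $\pi_\iota$.

\begin{defn}
Put $R_N=\Phi(F_N)$. An element $m\in F(k)$ defines a map $I(\kk S_k)\to F_k$, and hence a morphism $\widehat m:A^{[k]}\to R_k$.
\end{defn}

By construction $\widehat{\iota_*m}=\widehat m\circ\pi_\iota$, and $R_0=\one$. When $A=V_n$, the functor $\Phi$ is evaluation at $[n]$, so $R_N=F_N(n)$.

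\begin{lem}\label{Mono}
The morphisms $R_{N-1}\to R_N$ are monomorphisms.
\end{lem}

\begin{proof}
The functor $I$ takes free resolutions to free resolutions. So for an $S_N$-module $W$ we have $L_1\Phi(I(W))=H_1(S_N,A^{[N]}\otimes W)$, which vanishes by \emph{Lemma \ref{Tate}}. Now use \emph{Lemma \ref{Graded}}.
\end{proof}

We write $R$ for $R_N$ with $N$ as large as the context requires, and $u:\one\to R$ for the resulting monomorphism.

\subsection{The $p$-adic Dimension} \

Let $S_l$ permute the last $l$ entries of $A^{[b+l]}$. Then $\pi^\vee:A^{[b]}\to A^{[b+l]}$ lands in the invariants, and $\pi$ factors through the coinvariants. So we may define
\[ c_{b,l}=\pi\circ\Nm^{-1}\circ\pi^\vee\in\End(A^{[b]}),\qquad t_l=c_{0,l}\in\kk. \]
For $A=V_n$ we have $c_{b,l}=\binom{n-b}{l}$. In general $t_1=\dim A$.

Let $\theta_l\in F(b+l)$ be the indicator function of the orders in which $b+1<\dots<b+l$. Its translates under $S_l$ sum to $1$. Hence for $m\in F(b)$ we have $\widehat{m\theta_l}\circ\Nm=\widehat m\circ\pi$ on the coinvariants, and therefore
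\[ \widehat{m\theta_l}\circ\pi^\vee=\widehat m\circ c_{b,l}. \tag{Eq1} \]

\begin{prop}\label{Padic}
There is a unique $t\in\Zp$ such that $c_{b,l}=\binom{t-b}{l}\mathrm{id}$ for all $b,l\geq0$.
\end{prop}

\begin{proof}
Tensor the definition of $t_l$ with $A^{[b]}$, and decompose $A^{[b]}\otimes A^{[l]}$ as in \emph{Lemma \ref{Orbit}} (1). The $S_l$-orbits of partial matchings are indexed by the matched subset of $[b]$. If this subset has $i$ elements, the orbit gives the $S_l$-object induced from the $S_{l-i}$-object $A^{[b+l-i]}$. Induction is compatible with invariants, coinvariants and the norm. Hence
\[ t_l\cdot\mathrm{id}=\sum_i\binom bi c_{b,l-i}. \]
By induction on $l$ the $c_{b,l}$ are scalars. Putting $T(z)=\sum_lt_lz^l$, we get $\sum_lc_{b,l}z^l=(1+z)^{-b}T(z)$.

Now consider $\theta_j\theta_l\in F(j+l)$, where $\theta_j$ refers to the first $j$ points and $\theta_l$ to the last $l$. This function is a sum of $\binom{j+l}{j}$ translates of $\theta_{j+l}$. Compose $\widehat{\theta_j\theta_l}$ with the invariant morphism $\pi^\vee:\one\to A^{[j+l]}$. By (Eq1) the result equals both $\binom{j+l}{j}t_{j+l}\,u$ and $c_{j,l}t_j\,u$. As $u\neq0$, the two scalars agree. In terms of $T$ this says that $T(z+w)=T(z)T\big(w/(1+z)\big)$, that is
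\[ T(z+w+zw)=T(z)T(w). \]
So $T$ defines an endomorphism of the multiplicative formal group. In characteristic $p$ these are exactly the series $(1+z)^t$ with $t\in\Zp$, and $t$ is determined by the series.
\end{proof}

\begin{defn}
We call $t$ the \emph{$p$-adic dimension} of $A$.
\end{defn}

The $p$-adic dimension reduces to $\dim A$ modulo $p$, and it is preserved by exact tensor functors. For $V_n$ it equals $n$.

\subsection{The Comparison Theorem} \

Let $t$ be the $p$-adic dimension of $A$. For $m'\in F^a(j)$, the morphism $\widehat{m'}\circ\pi^\vee:A^{[a]}\to R$ does not change when $m'$ is moved by $S_j$. Since $F^a(j)$ is free over $\kk S_j$, it depends only on the invariant $m=\sum_{\sigma\in S_j}\sigma m'$, and every invariant arises in this way. We denote this morphism by $\{m\}$.

The function $m^{(j+l)}$ is the sum of the $S_{j+l}$-translates of $m'\theta_l$. So (Eq1) and \emph{Proposition \ref{Padic}} give
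\[ \{m^{(j+l)}\}=\binom{t-a-j}{l}\{m\}. \tag{Eq2} \]
When $A=V_n$, an $S_n$-map $V_n^{[a]}\to F(n)$ is the same as an $S_{n-a}$-invariant element of $F^a(n-a)$. Under this identification $\{m\}$ is $m^{(n-a)}$.

\begin{lem}\label{Identity}
Let $m_j\in F^a(j)^{S_j}$ for $0\leq j\leq J$. Let $q>J$ be a power of $p$, and let $n\geq a+J$ satisfy $n\equiv t\pmod q$. If $\sum_j\{m_j\}$ vanishes for $V_n$, then it vanishes for $A$.
\end{lem}

\begin{proof}
We have $\sum_jm_j^{(n-a)}=0$. Reducing modulo $F^a_{J-1}$ and using \emph{Lemma \ref{Graded}}, we see that $m_J\in F^a_{J-1}(J)$. If $J=0$, this means that $m_0=0$. Otherwise \emph{Corollary \ref{Low}} (1) gives $m_J=\sum_{j<J}f_j^{(J)}$ with $f_j\in F^a(j)^{S_j}$. By (Eq2),
\[ \{m_J\}=\sum_{j<J}\binom{t-a-j}{J-j}\{f_j\} \]
holds for $A$. The same formula holds for $V_n$, since these binomial coefficients modulo $p$ depend only on $t$ modulo $q$. Substituting it lowers $J$, and the result follows by induction.
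\end{proof}

For $k\geq0$ let $s$ and $N$ be as in \emph{Theorem \ref{Section}}. Put
\[ J=s+k+N,\qquad n_0(k)=s+k+J, \]
and let $q(k)$ be the least power of $p$ greater than $J$.

\begin{thm}\label{Comparison}
Let $\delta=\dim A$, and let $\alpha:P\to Q$ and $v:\one\to Q$ be morphisms of $\cP(\delta)$, where $P$ and $Q$ have degree at most $k$. Suppose that $A^{[s]}\neq0$, and let $n\geq n_0(k)$ satisfy $n\equiv t\pmod{q(k)}$. If $v_n$ factors through $\im\alpha_n$, then $v_A$ factors through $\im\alpha_A$.
\end{thm}

\begin{proof}
Apply \emph{Theorem \ref{Section}} to the affine subspace $\alpha_n^{-1}(v_n(1))$ of $P_n$. By Frobenius reciprocity, the resulting $S_{n-s}$-invariant element is an $S_n$-map $h:V_n^{[s]}\to P_n\otimes F_N(n)$. It satisfies
\[ (\alpha\otimes1)\circ h=(v\otimes u)\circ\pi, \tag{Eq3} \]
where $\pi:X^{[s]}\to\one$.

By duality we may view $h$ as a map from $(X^{[s]}\otimes P)_n$ to $F_N(n)$. The source is a sum of modules $V_n^{[a]}$ with $a\leq s+k$, and $F_N(n)\subseteq F^a_N(n-a)$. So by \emph{Corollary \ref{Low}} (1) each component of $h$ has the form $\sum_{j\leq N}\{m_j\}$. The same expressions define a morphism $h_A:A^{[s]}\to P_A\otimes R$ in $\cC$.

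We claim that $h_A$ also satisfies (Eq3). View the difference of the two sides as a morphism from $X^{[s]}\otimes Q$ to $R$, and take its component on a summand $X^{[a]}$, where $a\leq s+k$. This is a sum of terms $\widehat m\circ\varphi$, with $m\in F(c)$, with $\varphi:X^{[a]}\to X^{[c]}$ in $\cP(\delta)$, and with $c\leq J$. By \emph{Lemma \ref{Orbit}} (2) and the rule $\widehat m\circ\pi_\iota=\widehat{\iota_*m}$, the component has the form $\sum_{j\leq J}\{m'_j\}$. The functions $m'_j$ are the same for $V_n$ and for $A$, because they were computed in $\cP(\delta)$. The component vanishes for $V_n$, so it vanishes for $A$ by \emph{Lemma \ref{Identity}}. This proves the claim.

It follows that the composite
\[ A^{[s]}\xrightarrow{\ \pi\ }\one\xrightarrow{\ v\ }\coker\alpha_A\xrightarrow{\ 1\otimes u\ }(\coker\alpha_A)\otimes R \]
is zero. The last arrow is a monomorphism by \emph{Lemma \ref{Mono}}. The first arrow is the transpose of the unit of the non-zero algebra $A^{[s]}$, so it is non-zero and hence an epimorphism. Therefore the middle arrow is zero.
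\end{proof}

\begin{cor}\label{Exact}
Let $f:P\to Q$ and $g:Q\to Q'$ be morphisms of $\cP(\delta)$ between objects of degree at most $k$. Let $A$ be an infinite \'etale algebra of dimension $\delta$ and $p$-adic dimension $t$. Let $n\geq n_0(2k)$ satisfy $n\equiv t\pmod{q(2k)}$. If $\ker g_n\subseteq\im f_n$, then $\ker g_A\subseteq\im f_A$.
\end{cor}

\begin{proof}
Using internal Hom objects, which have degree at most $2k$, define
\[ \alpha:\underline{\Hom}(Q,P)\oplus\underline{\Hom}(Q',Q)\to\underline{\Hom}(Q,Q),\qquad(h_1,h_2)\mapsto fh_1+h_2g. \]
Let $e$ be a linear projection of $Q_n$ onto $\ker g_n$. Then $e$ factors through $f_n$, and $1-e$ factors through $g_n$. So the identity of $Q_n$ lies in $\im\alpha_n$. By the theorem, the identity of $Q_A$ lies in $\im\alpha_A$.

The natural morphism $\underline{\Hom}(Q_A,Q_A)\to\underline{\Hom}(\ker g_A,\coker f_A)$ kills $\im\alpha_A$. Hence it kills the identity, which is to say that $\ker g_A\to\coker f_A$ is zero.
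\end{proof}

\section{The Envelopes}

In this last section we construct $\cS_t$ as a quotient of the universal abelian tensor category on $\cP(\delta)$. The comparison theorem then gives its universal property, and we finish by describing its center.

\subsection{The Category $\cS_t$} \

We use two formal constructions.

First, let $\Ab(\cP)$ be the free abelian category on $\cP=\cP(\delta)$, in the form given by Adelman \cite{Ade}. Each of its objects is
\[ H(f,g)=\im(\ker g\to\coker f) \]
for some composable morphisms $f,g$ of $\cP$. Its morphisms are induced by commutative diagrams in $\cP$. In particular, each subobject of an object of $\cP$ has the form $\varphi(\ker g)$ with $\varphi$ and $g$ in $\cP$.

Second, by Barbieri-Viale and Kahn \cite{BVK}, there is a Serre quotient $T(\cP)$ of $\Ab(\cP)$ which is a rigid abelian symmetric monoidal category with the following property. For every rigid abelian symmetric monoidal category $\cC$, restriction to $\cP$ is an equivalence from exact symmetric monoidal functors $T(\cP)\to\cC$ to additive symmetric monoidal functors $\cP\to\cC$.

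Fix $t\in\Zp$ and let $\delta=t\bmod p$. Choose an ultrafilter $\omega$ on the positive integers which contains the set $\{n\geq r: n\equiv t \bmod p^r\}$ for every $r$. The words \emph{almost all} will refer to $\omega$. Let $\cU$ be the ultraproduct of the categories $\Rep(S_n)$. It is a rigid abelian symmetric monoidal category, in which all operations are computed termwise. The algebras $V_n$ give a functor $\cP\to\cU$, and hence an exact functor $T(\cP)\to\cU$.

\begin{defn}
Let $\cS_t$ be the Serre quotient of $T(\cP)$ by the objects which vanish in $\cU$.
\end{defn}

These objects form a tensor ideal, so $\cS_t$ is again rigid abelian and symmetric monoidal. The functor $\cS_t\to\cU$ is exact and faithful. It follows that $X$ is infinite in $\cS_t$ and has $t_l=\binom tl$ for all $l$. \emph{Theorem \ref{Main}} will show that $\cS_t$ does not depend on $\omega$.

\begin{prop}\label{Envelope} \
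\begin{itemize}
\item[(1)] The functor $\cP(\delta)\to\cS_t$ is fully faithful. In particular $\End(\one)=\kk$.
\item[(2)] The category $\cS_t$ is pretannakian.
\item[(3)] If $\kk$ is finite, then $\cS_t$ is equivalent to the full subcategory of $\cU$ formed by the subquotients of objects of $\cP(\delta)$.
\end{itemize}
\end{prop}

\begin{proof}
(1): Faithfulness follows from \emph{Lemma \ref{Orbit}} (3). For fullness it suffices, by duality, to treat a morphism $w:\one\to Q$ of $\cS_t$ with $Q\in\cP$. Its graph is a subobject of $\one\oplus Q$, so it equals $(\varphi_1,\varphi_2)(\ker g)$ for some morphisms $\varphi_1,\varphi_2,g$ of $\cP$. Choose $k$ so that all internal Hom objects between the objects involved have degree at most $k$.

For almost all $n$ we have $n\geq n_0(k)$ and $n\equiv t\pmod{q(k)}$, and the subspace $(\varphi_1,\varphi_2)_n(\ker g_n)$ is the graph of an $S_n$-map. Fix one such $n$. By \emph{Lemma \ref{Orbit}} (3), this map is $v_n$ for some $v$ in $\cP$. Then $(\varphi_2-v\varphi_1)_n$ vanishes on $\ker g_n$. Equivalently, it lies in the image of the morphism of internal Hom objects given by composition with $g$. By \emph{Theorem \ref{Comparison}} applied to $A=V_{n'}$, the same holds for almost all $n'$. So $w=v$ in $\cU$, and hence in $\cS_t$.

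(2): Let $P\in\cP$ have degree at most $k$, and let $s$ and $N$ be the constants of \emph{Theorem \ref{Section}} for $2k$. Put
\[ \mathcal{E}_n=\big(\End_\kk(P_n)\otimes F_N(n)\big)^{S_{n-s}}. \]
As in the proof of \emph{Theorem \ref{Comparison}}, every element of $\mathcal{E}_n$ is given by expressions $\sum_{j\leq N}\{m_j\}$, one for each summand $X^{[a]}$ of $X^{[s]}\otimes P\otimes P$. These expressions range over a finite dimensional space that does not depend on $n$. So $\dim\mathcal{E}_n$ is bounded.

For a submodule $M\subseteq P_n$, the linear projections onto $M$ form an $S_n$-stable affine subspace of $\End_\kk(P_n)$. So \emph{Theorem \ref{Section}} gives an element $e_M\in\mathcal{E}_n$ all of whose values are projections onto $M$. Hence the assignment
\[ M\mapsto\{e\in\mathcal{E}_n:\text{every value of $e$ has image in }M\} \]
preserves strict inclusions, and the length of $P_n$ is bounded independently of $n$. Therefore $P$ has finite length in $\cU$, and so in $\cS_t$. Every object of $\cS_t$ is a subquotient of such a $P$.

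(3): Let $(M_n)$ be a subobject of $P$ in $\cU$. Then $M_n$ is the kernel of $1-e_{M_n}$, viewed as a map $P_n\to P_n\otimes V_n^{[s]}\otimes F(n)$. As $\kk$ is finite, there are only finitely many possible expressions for $e_{M_n}$, so one of them works for almost all $n$. This expression defines a morphism $P\to P\otimes X^{[s]}\otimes R$ in $\cS_t$ whose kernel realises $(M_n)$.

Thus the objects of $\cP$ have the same subobjects in $\cS_t$ as in $\cU$, and the same follows for all objects of $\cS_t$. Applying this to graphs of morphisms shows that $\cS_t\to\cU$ is full.
\end{proof}

\subsection{The Universal Property and the Center} \

\begin{thm}\label{Main}
Let $\cC$ be a tensor category over $\kk$.
\begin{itemize}
\item[(1)] For $n\geq0$, evaluation at $V_n$ is an equivalence from exact tensor functors $\Rep(S_n)\to\cC$ to the groupoid of \'etale algebras of size $n$ in $\cC$.
\item[(2)] For $t\in\Zp$, evaluation at $X$ is an equivalence from exact tensor functors $\cS_t\to\cC$ to the groupoid of infinite \'etale algebras of $p$-adic dimension $t$ in $\cC$.
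\end{itemize}
Every \'etale algebra in $\cC$ belongs to exactly one of these groupoids.
\end{thm}

\begin{proof}
The last sentence follows from \emph{Proposition \ref{Padic}}.

(1): This is the classical case (compare \cite[\S8]{Del}). If $A$ has size $n$, then \emph{Lemma \ref{Orbit}} (1) gives $A^{[n]}\otimes A\cong(A^{[n]})^{\oplus n}$. So the non-zero algebra $A^{[n]}$ is the $S_n$-torsor of trivialisations of $A$. Torsors correspond to exact tensor functors from $\Rep(S_n)$, the functor in this case being $W\mapsto(A^{[n]}\otimes W)^{S_n}$, and this functor sends $V_n$ to $A$.

(2): An exact tensor functor $\cS_t\to\cC$ is faithful, so it sends $X$ to an infinite algebra of $p$-adic dimension $t$.

Conversely let $A$ be such an algebra. It has dimension $\delta=t\bmod p$, so it gives a tensor functor $\cP(\delta)\to\cC$. This extends to an exact functor $T(\cP)\to\cC$. Suppose that the object $H(f,g)$ vanishes in $\cU$. Then $\ker g_n\subseteq\im f_n$ for almost all $n$, and in particular for some $n$ as in \emph{Corollary \ref{Exact}}. So $\ker g_A\subseteq\im f_A$, and $H(f,g)$ vanishes in $\cC$. Hence the functor factors through $\cS_t$.

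Finally, restriction along the Serre quotient $T(\cP)\to\cS_t$ is fully faithful on exact tensor functors. Restricting further to $\cP$ and evaluating at $X$ are also fully faithful, by the universal properties of $T(\cP)$ and of $\cP$.
\end{proof}

Together with \emph{Proposition \ref{Envelope}}, this proves the Main Theorem.

\begin{cor}\label{Local}
If $\delta\notin\mathbb{F}_p$, then $\cP(\delta)$ has no tensor functor to a tensor category. If $\delta\in\mathbb{F}_p$, then every faithful tensor functor from $\cP(\delta)$ to a tensor category extends to an exact tensor functor on $\cS_t$ for exactly one $t\in\Zp$. This $t$ reduces to $\delta$, and the extension is essentially unique. Thus the local abelian envelopes of $\cP(\delta)$ are precisely the categories $\cS_t$ with $t\bmod p=\delta$.
\end{cor}

\begin{proof}
The dimension of an \'etale algebra is the reduction of its $p$-adic dimension. A faithful functor sends $X$ to an infinite algebra, so \emph{Theorem \ref{Main}} (2) applies. Conversely, each $\cP(\delta)\to\cS_t$ is faithful.
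\end{proof}

Recall that the center $Z(\cC)$ of a category is the algebra of natural endomorphisms of its identity functor. For $\cP(\delta)$, an element of the center restricts to a central element of each partition algebra $\mathcal{A}_{2k}(\delta)$.

\begin{cor}\label{Center}
Let $\delta=t\bmod p$. Then restriction is an isomorphism $Z(\cS_t)\cong Z(\cP(\delta))$. In particular, the blocks of $\cS_t$ correspond bijectively to those of the Karoubi envelope of $\cP(\delta)$.
\end{cor}

\begin{proof}
Restriction is well defined by \emph{Proposition \ref{Envelope}} (1). It is injective because every object of $\cS_t$ is a subquotient of an object of $\cP(\delta)$.

An element of $Z(\cP(\delta))$ acts termwise on each composable pair $(f,g)$, and it commutes with all morphisms of such pairs. So it extends to an element of the center of $\Ab(\cP)$. This element descends to the Serre quotient $\cS_t$, which proves surjectivity.

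In both categories the blocks correspond to the primitive idempotents of the center.
\end{proof}

\end{document}
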